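\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\veps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\lap}{\lessapprox}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\title[Planar cubic Schr\"odinger equation with non-decaying data]{The planar cubic Schr\"odinger equation with non-decaying initial data}
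\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the speed at which the defocusing cubic Schr\"odinger equation in the plane transports energy, by a multilinear Kakeya argument for approximate conservation laws. It follows that the equation is globally well posed for smooth bounded data whose energy in discs of radius $R$ is $O(R^{\kappa})$ for some $\kappa<2$. For arbitrary smooth bounded data, which correspond to $\kappa=2$, we exclude blow-up at any polynomial rate.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Setting}

This article concerns the defocusing cubic Schr\"odinger equation
\begin{equation}\label{eq:NLS}
\begin{cases}
i\partial_t u+\Delta u=(|u|^2-b^2)u,\quad (t,x)\in\R\times\R^2,\\
u(0)=u_0\in C_b^\infty(\R^2),
\end{cases}
\end{equation}
where $b\geq0$ and $C_b^\infty(\R^2)$ consists of the functions which are bounded together with all their derivatives. For $b>0$ this is the Gross--Pitaevskii equation. A phase factor removes $b$, so it matters only through the local energy
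\[
e(f):=|\nabla f|^2+\tfrac12(|f|^2-b^2)^2,\qquad E_R(f):=\sup_{x\in\R^2}\int_{B(x,R)}e(f).
\]
Every $u_0\in C_b^\infty(\R^2)$ satisfies $E_R(u_0)\lesssim R^2$ and gives rise to a local solution. The mass and energy are in general infinite, and we ask when the solution is global.

On the line, this question was studied by Dodson--Soffer--Spencer \cite{DSS1}. Global solutions for data in $L^p$-based spaces with $p<\infty$ were obtained in \cite{DSS2,Schippa}. Recently Kotani--Wang--Xu--Zhang \cite{KWXZ} and Klaus \cite{Klaus} settled the case of smooth bounded data, using complete integrability. That tool is not available in the plane. There, global well-posedness is known for periodic data \cite{Bourgain}, for data of finite energy \cite{Gerard}, and for finitely many vortices of nonzero total degree \cite{BS}, in which case $E_R(u_0)\eqsim\log R$.

\subsection*{Transport of energy and transversality}

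The danger is that energy arrives from spatial infinity in finite time. The following heuristic locates the threshold. Suppose that a disc of radius $R$ holds energy $R^\kappa$. If this energy concentrates, it produces waves of frequency, and hence speed, $R^{\kappa/2}$. The time which they need to cross the disc tends to infinity with $R$ exactly when $\kappa<2$. To reach this threshold, one has to show that a solution with local energy $E$ creates essentially no frequencies above $E^{1/2+\veps}$. This has to hold over polynomially many local existence times, and without help from the mass, which is too large.

Su and Zhao \cite{SZ} obtained long-time estimates of a related kind for rough solutions in three dimensions. They pair the mass at high frequencies with the energy at low frequencies, which travels more slowly, and they induct on the frequency. We use both ideas. The first builds on bilinear virial identities \cite{PV}, and the second on the long-time Strichartz estimates of Dodson \cite{Dodson}. A planar version for higher powers is due to Wang \cite{Wang}.

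For a high-frequency wave $w$, such a pairing roughly controls $\iint e\,|w|^2$. This does not suffice for \eqref{eq:NLS}. The force $\nabla|u|^2$ which deflects $w$ is only bounded by $e^{3/4}$, and this is much larger than $e$ where the energy is spread out. Our main tool, Proposition \ref{prop:threequarters}, is a bound for $\iint e^{3/4}|w|^2$. We decompose $w$ into frequency caps, in the manner of Bourgain--Guth \cite{BG}. The mass of two separated caps and the low-frequency energy then flow in three transverse directions of space-time. To these flows we adapt Guth's proof \cite{Guth} of the multilinear Kakeya inequality of Bennett--Carbery--Tao \cite{BCT}. Only approximate conservation laws enter, so the argument applies to the nonlinear solution itself.

\subsection*{Main results}

Our first result covers the whole range below the threshold.

\begin{theorem}\label{thm:global}
Let $b\geq0$ and $\kappa\in[1,2)$, and let $u_0\in C_b^\infty(\R^2)$ be such that
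\begin{equation}\label{eq:growth}
\sup_{R\geq1}R^{-\kappa}E_R(u_0)<\infty.
\end{equation}
Then \eqref{eq:NLS} has a unique solution $u\in C(\R,C_b^\infty(\R^2))$. Moreover, for all $k\in\N_0$ and $\veps>0$ there exists a $C\geq0$ such that, for all $t\in\R$,
\begin{equation}\label{eq:poly}
\|u(t)\|_{W^{k,\infty}(\R^2)}\leq C(1+|t|)^{(k+1)\frac{\kappa}{2-\kappa}+\veps}.
\end{equation}
\end{theorem}

\begin{remark}
By H\"older's inequality, the theorem applies whenever $e(u_0)\in L^p(\R^2)$ for some $p<\infty$. However, no decay is required. The data may be arbitrary on a set $S$ with $|S\cap B(x,R)|\lesssim R^\kappa$ for all $x$ and $R\geq1$, if they are locally constant of modulus $b$ elsewhere. This allows for infinitely many vortices. Another example is the dark soliton $b\tanh(bx_2/\sqrt2)$ plus any element of $C_b^\infty(\R^2)$ supported in a strip.
\end{remark}

The second result requires no condition at infinity. In particular, it applies to quasi-periodic data.

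\begin{theorem}\label{thm:rate}
Let $b\geq0$ and $u_0\in C_b^\infty(\R^2)$, and suppose that the solution to \eqref{eq:NLS} has a finite maximal time of existence $T^*$. Then, for every $p\geq1$,
\[
\sup_{0\leq t<T^*}(T^*-t)^p\|u(t)\|_{W^{1,\infty}(\R^2)}=\infty.
\]
\end{theorem}

We do not prove global existence for $\kappa=2$, that is, for all of $C_b^\infty(\R^2)$. Our frequency bound loses an arbitrarily small power, and the endpoint leaves no room for such a loss.

\subsection*{Organization}
Section \ref{sec:streams} sets up local averages and a notion of approximately conserved density, which we call a stream. Section \ref{sec:trans} contains the estimates for transverse streams. In Section \ref{sec:laws} we construct streams from a solution and carry out the induction on frequency. The two theorems are proved in Section \ref{sec:wp}.

\subsection*{Notation}
We write $\lb x\rb=(1+|x|^2)^{1/2}$, and we use $\lesssim$ and $\eqsim$ for bounds up to constants. Fix a real radial $\chi\in C_c^\infty(B(0,2))$ with $\chi=1$ on $B(0,1)$, and a $\pi\in C_c^\infty(B(0,1))$ whose integer translates sum to one. The Fourier multipliers with symbols $\chi((\xi-c)/\sigma)$ and $\pi((\xi-c)/\sigma)$ are $P_{c,\sigma}$ and $\Pi_{c,\sigma}$. We set $P_{\leq\sigma}:=P_{0,\sigma}$ and $P_{>\sigma}:=1-P_{\leq\sigma}$. To \emph{expand $f$ into $\sigma$-caps} is to write $f=\sum_{c\in\sigma\Z^2}\Pi_{c,\sigma}P_{c,\sigma}f$. A bounded function is \emph{band-limited} if its spatial frequencies lie in $B(0,100)$. A function $W\geq0$ is \emph{essentially constant at scale $r$} if $W(x)\eqsim W(y)$ for $|x-y|\leq r$.

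\section{Local averages and streams}\label{sec:streams}

In this section we collect the tools which replace global integrals and exact conservation laws. In Sections \ref{sec:streams}--\ref{sec:laws} we fix $N_0\in\N$ and parameters
\[
H\leq\Theta\leq\La\leq H^{N_0},\qquad \Theta^{-1}\leq\la\leq H^{-7},\qquad \la_k:=H^k\la,
\]
with $H$ large in terms of $N_0$. Implicit constants may depend on $N_0$. We write $X\lap Y$ if $X\lesssim\Theta^CY$ for an \emph{absolute} constant $C$. Thus $\log\La$ and fixed powers of $H$ and $1/\la$ are $\lap1$. An iteration which multiplies a scale in $[1,\La]$ by $H$ at each step has at most $N_0$ steps, so it may lose a constant factor per step.

We also fix a compact interval $I$ with $|I|\leq\La$, and we set
\begin{gather*}
\|g\|_{\ul}:=\sup_x\int_{B(x,\La)}|g|,\qquad \|g\|:=\sup_x\int_I\int_{B(x,\La)}|g|,\\
M(f):=\sup_{t\in I}\big\||f(t)|^2\big\|_{\ul}.
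\end{gather*}
The two norms do not increase under spatial convolution with a probability measure.

\subsection{Local averages}

Fix an even $\phi$ with $\int\phi=1$, Fourier support in $B(0,1)$, $\phi\eqsim\lb x\rb^{-3}$ and $|\nabla\phi|\lesssim\phi$. One obtains it by convolving $\lb x\rb^{-3}$ with a suitable non-negative Schwartz function. Set
\[
\phi_r:=r^{-2}\phi(\cdot/r),\qquad A_rg:=\phi_r*g,\qquad |f|_r:=(A_r|f|^2)^{1/2}.
\]
Since $\phi_r$ is comparable to the Poisson kernel, the following hold for $g\geq0$ and $0<r\lesssim R\lesssim\La$. We often use them without comment.
\begin{itemize}
\item[(A1)] One has $A_rA_Rg\eqsim A_Rg$ and $r^2A_rg\lesssim R^2A_Rg\lesssim\|g\|_{\ul}$, as well as $A_rg(y)\lesssim\lb(x-y)/r\rb^3A_rg(x)$. For each unit vector $\mathbf n$,
\begin{equation}\label{eq:line}
\int_{-R}^RA_rg(x+s\mathbf n)\,ds\lesssim r^{-1}R^2A_Rg(x).
\end{equation}
\item[(A2)] If $|k|\lesssim\phi_r$, then $|k*f|\lesssim|f|_r$ and $|k*f|_R\lesssim|f|_R$. This includes the local forms of Bernstein's inequality.
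\item[(A3)] If $W$ is essentially constant at scale $R$, then $W\lesssim A_RW$. Hence $\int Wg$ and $\int WA_rg$ are both $\lesssim\int WA_Rg$.
\item[(A4)] Let $T$ be a linear or multilinear Fourier multiplier whose symbol has derivatives $\lap1$ on bounded sets, up to a large fixed order. Then $|T(f_1,\dots,f_n)|\lap\prod_j|f_j|_1$ for band-limited $f_j$. This follows from kernel bounds and $|f_j(x-y)|\lesssim\lb y\rb^{3/2}|f_j|_1(x)$.
\end{itemize}

The first estimate in the next lemma is the classical pointwise bound for square functions over congruent cubes.

\begin{lemma}\label{lem:Bessel}
Let $\sigma>0$, let $c$ range over $\sigma_0\Z^2$ for some $\sigma_0\eqsim\sigma$, and set $\psi_\sigma(x):=\sigma^2\lb\sigma x\rb^{-20}$. Then $\sum_c|P_{c,\sigma}f|^2\lesssim\psi_\sigma*|f|^2\lesssim|f|_{1/\sigma}^2$ and
\begin{equation}\label{eq:comm}
\sum_c\big|[P_{c,\sigma},V]f(x)\big|^2\lesssim\int\psi_\sigma(x-y)|V(y)-V(x)|^2|f(y)|^2\,dy.
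\end{equation}
Moreover, let $\nu\geq\sigma$, let $F$ be essentially constant at scale $1/\nu$, and suppose that the $L^2$-average of $g$ over each $B(x,1/\nu)$ is at most $F(x)$. Then
\begin{equation}\label{eq:source}
\Big\|\sum_c|P_{c,\sigma}f|\,|P_{c,\sigma}g|\Big\|\lesssim\frac\nu\sigma\big\||f|_{1/\sigma}F\big\|.
\end{equation}
\end{lemma}

\begin{proof}
Up to normalization, the $P_{c,\sigma}f(x)$ are the Fourier coefficients of the periodization of $y\mapsto\sigma^2\check\chi(\sigma y)f(x-y)$. Bessel's inequality gives the first claim, and \eqref{eq:comm} is its application to $(V-V(x))f$. Next, tile the plane by squares of side $1/\nu$. The inclusion $\ell^1\subseteq\ell^2$ yields
\[
(\psi_\sigma*|g|^2)^{1/2}(x)\lesssim\frac\nu\sigma\int\sigma^2\lb\sigma(x-y)\rb^{-10}F(y)\,dy.
\]
By Cauchy--Schwarz and (A1), the sum in \eqref{eq:source} is $\lesssim\frac\nu\sigma A_{1/\sigma}(|f|_{1/\sigma}F)$.
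\end{proof}

\subsection{A bilinear quantity}

For $a,a'\in\mu\Z^2$, write $a\sim a'$ if $100\mu\leq|a-a'|\leq10^4\mu$. Set
\[
Q_{\mu,r}f:=\sum_{a\sim a'}|P_{a,\mu}f|_r|P_{a',\mu}f|_r,\qquad
\Q(f):=\sup_{1\leq1/\mu\leq r\leq\La}\mu^2r\big\|(Q_{\mu,r}f)^2\big\|.
\]
Note that $Q_{\mu,r}f\lesssim|f|_r^2$, and that $Q_{\mu,r}(Tf)\lap Q_{\mu,r}f$ for linear $T$ as in (A4). For $\mu=2^j/\La\leq1$ with $j\in\N_0$, let $L_\mu:=P_{\leq2^{10}\mu}-P_{\leq2^9\mu}$, and let $L_0:=P_{\leq2^9/\La}$. Then $L_0+\sum_\mu L_\mu=1$ on products of two band-limited functions.

\begin{lemma}\label{lem:Q}
Let $f$ and $g$ be band-limited, with $M(f),M(g)\leq M$. Then
\begin{gather}
\big|L_\mu|f|^2\big|+\mu^{-1}\big|\nabla L_\mu|f|^2\big|\lesssim Q_{\mu,1/\mu}f,\qquad \big|\nabla L_0|f|^2\big|\lesssim M\La^{-3},\label{eq:LQ}\\
\big\||f|^5\big\|\lap M^{1/2}\Q(f)+M^{5/2},\qquad \Q(f+g)\lesssim\Q(f)+M\big\||g|^2\big\|.\label{eq:L5}
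\end{gather}
\end{lemma}

\begin{proof}
Expand $f$ and $\bar f$ into $\mu$-caps. Only pairs $a\sim a'$ contribute to $L_\mu|f|^2$, so \eqref{eq:LQ} follows from kernel bounds. Since also $|L_\mu|f|^2|\lesssim\mu^2M$, we get $\||L_\mu|f|^2|^{5/2}\|\lesssim M^{1/2}\Q(f)$. Summing over $\mu$ and using $|L_0|f|^2|\lesssim M\La^{-2}$ gives the first part of \eqref{eq:L5}. The second follows from $Q_{\mu,r}(f+g)\lesssim Q_{\mu,r}f+M^{1/2}r^{-1}|g|_r$.
\end{proof}

\subsection{Streams}

\begin{definition}
A function $\rho\geq0$ on $I\times\R^2$ is a \emph{stream above scale $r_0$}, with \emph{velocity} $2c$, \emph{spread} $\theta$ and \emph{defect} $g\geq0$, if
\[
|(\partial_t+2c\cdot\nabla)A_r\rho|\leq\frac\theta rA_r\rho+A_rg\qquad\text{for all }r_0\leq r\leq\La.
\]
Its \emph{size} is $\sup_{t\in I}\|\rho(t)\|_{\ul}+\|g\|$.
\end{definition}

By Gr\"onwall's inequality, on each space-time segment $J$ which is parallel to $(1,2c)$ and has duration $\lesssim r/\theta$, one has
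\begin{equation}\label{eq:transport}
\sup_JA_r\rho\lesssim\inf_JA_r\rho+\int_JA_rg\,dt.
\end{equation}
A frequency cap exchanges mass with its neighbours. To absorb this exchange, we associate with a function $z$ the densities
\[
\rho_{c,\sigma}:=\sum_{n=0}^{4N_0}H^{-n/2}|P_{c,2^{12n}\sigma}z|^2,\qquad c\in\sigma\Z^2.
\]
By Lemma \ref{lem:Bessel}, $\sum_cA_r\rho_{c,\sigma}\lesssim|z|_r^2$ for $r\geq1/\sigma$.

\begin{definition}
A band-limited $z$ is \emph{$Y$-regular} if $M(z)\leq Y$ and the following holds for each $\sigma\in[1/\La,\la]$. The $\rho_{c,\sigma}$ with $|c|\geq\la_3$ are streams above scale $1/\sigma$, with velocity $2c$, spread $H\sigma$, and defects such that $\|\sum_cg_{c,\sigma}\|\leq Y/\sigma$.
\end{definition}

\section{Transversality estimates}\label{sec:trans}

In this section we prove two space-time estimates for a $Y$-regular function $z$. No equation is used. Fix $x_0\in\R^2$, let $\omega:=\La^2\phi_\La(\cdot-x_0)$, and write $\int_\omega F:=\iint_{\R\times\R^2}F\omega\,dx\,dt$. For $F\geq0$ supported in $I\times\R^2$ one has $\sup_{x_0}\int_\omega F\eqsim\|F\|$. Note that $\omega$ is essentially constant at scale $\La$, and that $A_r\omega\eqsim\omega$ for $r\leq\La$.

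We extend each $\rho_{c,\sigma}$ by zero outside $I$, and we add to its defect the measures $\rho_{c,\sigma}(t)\delta_t$ for the two endpoints $t$ of $I$. Then \eqref{eq:transport} holds on all of $\R\times\R^2$, and still $\sum_c\int_\omega g_{c,\sigma}\lesssim Y/\sigma$.

\subsection{A bilinear estimate}

The following is a version for streams of the bilinear virial estimate in \cite{PV}.

\begin{proposition}\label{prop:bilinear}
Let $z$ be $Y$-regular. Then $\Q(P_{>\la_4}z)\lap Y^2$.
\end{proposition}

\begin{proof}
Write $z':=P_{>\la_4}z$ and $p_a:=|P_{a,\mu}z'|_r$. Trivially $\mu^2r\|(Q_{\mu,r}z')^2\|\lesssim\mu^2\La Y^2$, so we may assume that $\mu\geq H^3/\La$. Given $a_1\sim a_1'$ and $a_2\sim a_2'$, we bound $p_{a_1}p_{a_1'}p_{a_2}p_{a_2'}$ by $p_{a_1}^2p_{a_2}^2+p_{a_1'}^2p_{a_2'}^2$ if $|a_1-a_2|\geq10^5\mu$, and by $p_{a_1}^2p_{a_1'}^2+p_{a_2}^2p_{a_2'}^2$ otherwise. This gives
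\[
(Q_{\mu,r}z')^2\lesssim\sum_{|a-a'|\geq100\mu}p_a^2p_{a'}^2.
\]
Consider the terms with $d\leq|a-a'|<2d$, where $100\mu\leq d\lesssim1$. Sum the $p_a^2$ over squares of diameter $d/100$ using Lemma \ref{lem:Bessel}, and expand the result into $\sigma$-caps, for $\sigma:=\min(d/H^3,\la)$. Replacing $r$ by $\max(r,1/\sigma)$ costs a factor $\lap1$. Hence it suffices to show, for $1/\sigma\leq r\leq\La$, that
\[
\B(r):=d\,r\sum\int_\omega A_r\rho_{c_1,\sigma}\,A_r\rho_{c_2,\sigma}\lap Y^2/d.
\]
Here the sum is over $|c_1|,|c_2|\geq\la_3$ with $d/2\leq|c_1-c_2|\leq3d$.

Let $R:=Hr$. If $R>\min(d,1)\La$, then $\B(r)\lesssim d\,r^{-1}\La Y^2\lap Y^2$. Otherwise, fix a pair, set $f_j:=A_r\rho_{c_j,\sigma}$ and $\mathbf n:=(c_1-c_2)/|c_1-c_2|$, and consider
\[
\Psi(t):=\int_{\R^2}\omega(x)\int_0^R\Big(1-\frac sR\Big)f_1(t,x)f_2(t,x+s\mathbf n)\,ds\,dx.
\]
To differentiate $\Psi$, we apply $\partial_t+2c_1\cdot\nabla$ to the integrand. On the factor $f_2$ this acts as $\partial_t+2c_2\cdot\nabla+2|c_1-c_2|\partial_s$. Integration by parts in $s$ produces the main term $-2|c_1-c_2|\int\omega f_1f_2\,dx$. The remaining terms which involve no defect come from the derivative of $1-s/R$, the spreads, and $\nabla\omega$. By \eqref{eq:line} they are
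\[
\lesssim\frac dR\int\omega f_1\int_0^Rf_2(x+s\mathbf n)\,ds\,dx\lesssim\frac{dR}r\int\omega f_1\,A_R\rho_{c_2,\sigma}\,dx.
\]
In the terms with a defect, and in the endpoint values of $\Psi$, we use that the integral of $f_j$ over a spatial segment of length $R$ is $\lesssim Y/r$. Integrating over $I$, summing over the pairs and using (A3), we find that $\B(r)\lesssim\B(Hr)+\Theta^CY^2/d$. Iteration concludes the proof.
\end{proof}

\subsection{The estimate with exponent $3/4$}

\begin{proposition}\label{prop:threequarters}
Let $z$ be $Y$-regular. Let $\eta$ be a stream above scale $1/\la$, with velocity $2c_0=O(1)$, spread $\la_5$ and size $E$. Let $c_*\in\la\Z^2$ be such that $|c_*|\geq\la_4$ and $|c_*-c_0|\geq\la_6$. Then, for all $r,r'\in[1,\La]$,
\[
\big\|(A_r\eta)^{3/4}|P_{c_*,\la}z|_{r'}^2\big\|\lap E^{3/4}Y.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Reductions.} We may assume that $E=1$. The assumptions on $\eta$ are preserved by spatial translations and by $A_r$, so it suffices to bound $\int_\omega\eta^{3/4}|P_{c_*,\la}z|^2$. After a Galilean transformation, which shifts the lattices and changes $\|\cdot\|$ by a bounded factor, we have $c_0=0$. Set $D:=|c_*|$, so that $\la_6\leq D\lesssim1$. All centres $c$ below lie within $O(\la)$ of $c_*$.

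Add to $\eta$ the time integral of its defect, and extend the result outside $I$ by its endpoint values. Then $\|\eta(t)\|_{\ul}\lesssim1$, and \eqref{eq:transport} gives
\begin{equation}\label{eq:slow}
A_r\eta(t,x)\eqsim A_r\eta(t',x)\qquad\text{if }|t-t'|\lesssim Hr/D\text{ and }1/\la\leq r\leq\La.
\end{equation}
Let $T_R^cF(t,x)$ be the average of $F(t+s,x+2cs)$ over $|s|\leq R/D$. For $1/\sigma\leq r\leq\La$, \eqref{eq:transport} also gives
\begin{equation}\label{eq:fast}
A_r\rho_{c,\sigma}\lesssim T_{Hr}^cA_r\Big(\rho_{c,\sigma}+\frac{Hr}Dg_{c,\sigma}\Big).
\end{equation}
Moreover,
\begin{equation}\label{eq:flux}
T_R^c(rA_r\eta)\lesssim RA_R\eta\qquad\text{for }1/\la\leq r\leq R\leq\La.
\end{equation}
For $R\leq Hr$ this follows from \eqref{eq:slow} and \eqref{eq:line}. For larger $R$ one iterates, using that $T_R^c\lesssim T_R^cT_{Hr}^c$ on non-negative functions.

\emph{Step 2: Two directions.} We claim that, for $1/\la\leq1/\sigma\leq r\leq\La$,
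\begin{equation}\label{eq:two}
\sum_c\int_\omega rA_r\eta\,A_r\rho_{c,\sigma}\lap Y.
\end{equation}
By Lemma \ref{lem:Bessel}, $\sum_cA_r\rho_{c,\sigma}$ is bounded by $O(1)$ terms $A_r\rho_{c,\la}$. So consider a single $\rho=\rho_{c,\la}$ with defect $g$, and call the integral $\B(r)$. If $R:=Hr>\La$, then $\B(r)\lesssim r^{-1}\La Y\lap Y$. Otherwise \eqref{eq:fast}, \eqref{eq:flux} and (A3) yield
\[
\B(r)\lesssim\int_\omega RA_R\eta\,A_r\Big(\rho+\frac RDg\Big)\lesssim\B(R)+D^{-1}\int_\omega g,
\]
and \eqref{eq:two} follows by iteration.

\emph{Step 3: Three directions.} Let $H^3/\La\leq\sigma\leq\la$ and $r_0:=H^3/\sigma$. Call two centres $c_1,c_2$ of $(1/r_0)$-caps \emph{transverse} if $d:=|c_1-c_2|$ satisfies $\sigma/H\leq d\lesssim\sigma$ and $|c_1\wedge c_2|\gtrsim Dd$. Each centre belongs to $\lap1$ such pairs. With $\rho_j:=\rho_{c_j,1/r_0}$ and $g_j:=g_{c_j,1/r_0}$, we claim that
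\begin{equation}\label{eq:three}
\sum_{\text{transverse}}\int_\omega(A_{r_0}\eta\,A_{r_0}\rho_1\,A_{r_0}\rho_2)^{1/2}\lap Y/\sigma.
\end{equation}
Set $r_n:=(4H)^nr_0$ and $R_n:=r_nDH/\sigma$, and let $n_*\geq0$ be minimal with $R_{n_*+1}>\La$. For a fixed pair, let $\M_0:=A_{r_0}$ and $\M_n:=T^{c_1}_{r_nD/d}A_{r_n}$ for $1\leq n\leq n_*$, and set
\[
\T_n:=\int_\omega(\M_n\eta\,\M_n\rho_1\,\M_n\rho_2)^{1/2},\qquad \B_n:=\int_\omega r_n\M_n\eta\,\M_n(\rho_1+\rho_2).
\]
Summed over the pairs, $\B_n$ is $\lap Y$. For $n=0$ this is \eqref{eq:two}. For $n\geq1$, \eqref{eq:flux} gives $r_n\M_n\eta\lap R_nA_{R_n}\eta$. By \eqref{eq:slow}, this weight is essentially constant along the segments which define $\M_n$, so (A3) reduces the claim to \eqref{eq:two} at scale $R_n$. Also, $\T_{n_*}\lesssim r_{n_*}^{-1}\int_\omega(\rho_1+\rho_2)$ and $r_{n_*}^{-1}\lap(\sigma\La)^{-1}$, so the sum of $\T_{n_*}$ over the pairs is $\lap Y/\sigma$.

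Now let $n<n_*$, and consider the parallelepiped
\[
\Omega:=\Big\{\frac{s_0}D(1,0)+\frac{s_1}d(1,2c_1)+\frac{s_2}d(1,2c_2)\;\Big|\;|s_0|,|s_1|,|s_2|\leq Hr_n\Big\}.
\]
By transversality it has volume $\eqsim(Hr_n)^3/d$. On $\Omega$ one has $|t|\leq3Hr_n/d$, $|x-2c_1t|\lesssim Hr_n$ and $|x|\lesssim\La$. Comparing kernels, we see that the average of $\M_nF$ over $(t,x)+\Omega$ is $\lesssim\M_{n+1}F(t,x)$, for $F\geq0$.

Let $\alpha:=\sigma/r_n$ and $f_0:=\min(\M_n\eta,\alpha^2)$, so that $(\M_n\eta)^{1/2}\leq f_0^{1/2}+\alpha^{-1}\M_n\eta$. The second term contributes at most $\sigma^{-1}\B_n$ to $\T_n$. On a translate of $\Omega$, \eqref{eq:slow} bounds $f_0$ by a multiple of its average in the variable $s_0$. The spread of $\rho_j$ is $\sigma/H^2\leq d/H$. Hence \eqref{eq:transport} bounds $\M_n\rho_j$ by a multiple of the average of $\M_n(\rho_j+\frac{Hr_n}dg_j)$ in the variable $s_j$. By the Loomis--Whitney inequality, the average of $(f_0\,\M_n\rho_1\,\M_n\rho_2)^{1/2}$ over $(t,x)+\Omega$ is therefore
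\begin{align*}
&\lesssim\min(m_0,\alpha^2)^{1/2}(m_1+G)^{1/2}(m_2+G)^{1/2}\\
&\leq(m_0m_1m_2)^{1/2}+\alpha^{-1}m_0(m_1+m_2)+2\alpha G,
\end{align*}
where $m_0:=\M_{n+1}\eta$, $m_j:=\M_{n+1}\rho_j$ and $G:=\frac{Hr_n}d\M_{n+1}(g_1+g_2)$ are evaluated at $(t,x)$. Integration gives
\[
\T_n\lesssim\T_{n+1}+\sigma^{-1}(\B_n+\B_{n+1})+H^2\int_\omega(g_1+g_2).
\]
Summing over the pairs and iterating proves \eqref{eq:three}.

\emph{Step 4: Induction on the size of the caps.} For $\sigma=\la,\la/H,\la/H^2,\dots$, set
\[
\I(\sigma):=\sum_c\int_\omega(A_{1/\sigma}\eta)^{3/4}A_{1/\sigma}\rho_{c,\sigma},
\]
where the range of $c$ is enlarged by $O(\sigma)$ in passing from $\sigma$ to $\sigma/H$. By (A2), (A3) and Jensen's inequality, it suffices to show that $\I(\la)\lap Y$. If $\sigma<H^3/\La$, then $\I(\sigma)\lesssim\sigma^{3/2}\La Y\lap Y$. So it remains to prove, for $\sigma\geq H^3/\La$, that
\begin{equation}\label{eq:capstep}
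\I(\sigma)\lesssim\I(\sigma/H)+\Theta^CY.
\end{equation}

Write $r:=1/\sigma$, $R:=Hr$ and $W:=\min(A_r\eta,\sigma^4)^{3/4}$. Then $(A_r\eta)^{3/4}\leq W+rA_r\eta$, and \eqref{eq:two} handles the second term. To $\int_\omega WA_r\rho_{c,\sigma}$ we apply \eqref{eq:fast}. The defects contribute $\lesssim\sigma^3(R/D)(Y/\sigma)\lap Y$ in total. In the main term, \eqref{eq:slow} allows us to drop the time shift in $T_R^c$. This leaves $\int_\omega W\,S_cA_r\rho_{c,\sigma}$, where
\[
S_cF(x):=\int_\R\varphi(s)F(x+sR\hat c)\,ds,\qquad \hat c:=c/|c|.
\]
Here $\varphi\geq0$ is a Schwartz function with Fourier support in $[-1,1]$ and $\varphi\geq1$ on $[-3,3]$.

Expand each function $P_{c,2^{12n}\sigma}z$ occurring in $\rho_{c,\sigma}$ into $(1/R)$-caps. The operator $S_c$ annihilates the product of the cap at $a$ and the conjugate of the cap at $a'$, unless $|(a-a')\cdot\hat c|\leq3/R$. Therefore
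\[
S_cA_r\rho_{c,\sigma}\lesssim\sum_{a,a'}|P_{a,1/R}z|_R|P_{a',1/R}z|_R,
\]
where $a,a'$ satisfy this condition and lie within $O(\sigma)$ of $c$. Each $a$ arises from $O(1)$ centres $c$, and $A_RW\lesssim(A_R\eta)^{3/4}$. Hence, by (A3), the terms with $|a-a'|\leq30/R$ contribute $\lesssim\I(\sigma/H)$.

In the other terms we expand both factors into $(\sigma/H^3)$-caps, at a cost $\lap1$. The resulting centres satisfy $|c_1-c_2|\geq24/R$ and $|(c_1-c_2)\cdot\hat c|\leq9/R$, so they are transverse. Since $W\leq\sigma(A_r\eta)^{1/2}\lap\sigma(A_{r_0}\eta)^{1/2}$, these terms contribute $\lap Y$, by \eqref{eq:three}. This proves \eqref{eq:capstep}.
\end{proof}

\section{Approximate conservation laws}\label{sec:laws}

In this section we show that a solution of small local energy does not move energy to frequencies near one. We work with local forms of almost conservation laws, in the spirit of \cite{CKSTT,IT,SZ}. Assume that
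\begin{equation}\label{eq:params}
\La^{-1}\leq\veps,\qquad b^3\La\leq\veps,\qquad 0<\zeta\leq\La^{-4},
\end{equation}
and that $v\in C^1(I,L^\infty(\R^2))$ has frequencies in $B(0,2)$ and satisfies
\begin{equation}\label{eq:v}
i\partial_tv+\Delta v=(|v|^2-b^2)v+f,\qquad |f|\leq\zeta,\qquad \sup_{t\in I}\|e(v(t))\|_{\ul}\leq\veps.
\end{equation}

\begin{proposition}\label{prop:main}
There exists a $\gamma\in(0,1/8]$ such that the following holds. Let $N\in\N$, and let $\veps$ be small in terms of $N$. Suppose that $|I|\leq\La$, that \eqref{eq:params} and \eqref{eq:v} hold with $\zeta\geq\veps^N$, and that $\|P_{>\veps^{2\gamma}}v(t_0)\|_{L^\infty}\leq\zeta$ for some $t_0\in I$. Then
\[
\|P_{>\veps^\gamma}v\|_{L^\infty(I\times\R^2)}\leq\La^4\zeta.
\]
\end{proposition}

\subsection{Definitions}

Suppose that $\veps\leq\Theta^{-4}$. Set $h_0:=P_{>\la}v$, $M_\la(I):=M(h_0)$ and
\begin{equation}\label{eq:X}
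X_\la(I):=\sup\big\|(A_r|v|^4)^{3/4}|h_0|_{r'}^2\big\|+\sup\big\||\nabla P_{c,\la}v|_r^{3/2}|P_{c',\la}v|_{r'}^2\big\|+\Q(h_0).
\end{equation}
The suprema are over $r,r'\in[1,\La]$ and $c,c'\in\R^2$ with $|c'|\geq10\la$ and $|c-c'|\geq10\la$. The energy bound gives $M_\la\lap\veps$ and $|v|\lesssim|v|_1\leq U:=(A_1|v|^4)^{1/4}\lesssim\veps^{1/4}\leq\la$.

Up to and including Lemma \ref{lem:step}, we assume that $X_\la\leq\veps$, and we write
\begin{gather*}
Z:=X_\la+\veps M_\la+\La^5\zeta^2\lap\veps,\\
\ell:=P_{\leq\la_2}v,\qquad w:=P_{>\la_3/100}v,\qquad G:=U^3+|\nabla\ell|_1^{3/2}+\veps/\La.
\end{gather*}
Expanding $\nabla\ell$ and $w$ into $\la$-caps, and using $\zeta|w|_r\leq\veps\La^{-1}|w|_r^2+\La^2\zeta^2$, we obtain
\begin{equation}\label{eq:G}
\big\|(G+A_rG)|w|_{r'}^2\big\|+\big\|\zeta|w|_r\big\|\lap Z\qquad\text{for }r,r'\in[1,\La].
\end{equation}

\begin{lemma}\label{lem:four}
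Let $|c_1-c_2+c_3-c_4|\lesssim\la$, and suppose that one of the following holds:
\begin{enumerate}
\item[(i)] all $|c_j|\geq\la_1/2$, and the set of the $c_j$ has diameter at least $\la_1$;
\item[(ii)] one $|c_j|$ is at most $3\la_1$, and the others are at least $\la_2/2$.
\end{enumerate}
Then $\|\prod_{j=1}^4|P_{c_j,\la}v|_{r_j}\|\lap Z$ for all $r_1,\dots,r_4\in[1,\La]$.
\end{lemma}

\begin{proof}
Call the factors $p_j$. If $|c_j|\geq10\la$, then $p_j^2\lesssim p_j^{3/2}\lap|\nabla P_{c_j,\la}v|_{r_j}^{3/2}$. Up to $O(\la)$, the $c_j$ are consecutive vertices of a parallelogram. In case (i), two opposite sides have length at least $\la_1/3$, say $c_1c_2$ and $c_3c_4$, and we use $p_1p_2p_3p_4\leq p_1^2p_2^2+p_3^2p_4^2$. In case (ii), say $|c_1|\leq3\la_1$. Then $c_3$ has distance at least $\la_2/3$ from $c_2$ and $c_4$, and we use $p_1p_2p_3p_4\leq(p_1^3+p_3^{3/2})(p_2^2+p_4^2)$. Every resulting term is controlled by \eqref{eq:X}.
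\end{proof}

\subsection{Mass at high frequencies}

A normal form removes the non-resonant term $\ell^2\bar v$. Set
\[
h:=v-\ell,\qquad w_1:=P_{>\la_3/8}v,\qquad \beta:=\tfrac12\ell^2\Delta^{-1}\bar w_1,\qquad z:=h-\beta.
\]
By (A4), \eqref{eq:G} and \eqref{eq:L5},
\begin{equation}\label{eq:beta}
|\beta|\lap U^2|w|_1,\qquad |z|\lap|h_0|_1,\qquad \big\||\beta|^2\big\|+\Q(z)\lap Z.
\end{equation}

\begin{lemma}\label{lem:mass}
The function $z$ is $Y$-regular for some $Y\lap M_\la+Z$. Moreover, its defects satisfy $\|\sum_cg_{c,\sigma}\|\lap Z/\sigma$.
\end{lemma}

\begin{proof}
Write $S:=i\partial_t+\Delta$, $\ell_1:=P_{\leq\la_1}v$ and $m:=\ell-\ell_1$. Then
\begin{gather*}
|v|^2v=|\ell|^2\ell+2|\ell|^2h+\ell^2\bar h+Vh+F_1,\\
V:=|h+m|^2-|m|^2,\qquad F_1:=2|h|^2\ell_1+h^2\bar\ell_1+|h|^2m.
\end{gather*}
Since $S\bar w_1=2\Delta\bar w_1-\overline{Sw_1}$, we have
\[
S\beta=\ell^2\bar w_1-\tfrac12\ell^2\Delta^{-1}\overline{Sw_1}+(\ell S\ell+\nabla\ell\cdot\nabla\ell)\Delta^{-1}\bar w_1+2\ell\nabla\ell\cdot\nabla\Delta^{-1}\bar w_1.
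\]
Here $|S\ell|\lap U^3+b^2U+\zeta$. Also $|Sw_1|\lap(U^2+b^2)|w|_1+\zeta$, because three factors $v-w$ cannot reach frequency $\la_3/8$. So at frequencies $|\xi|\geq\la_3/2$ one has
\[
Sz=(V_0+V)z+F_1+F_2,\qquad V_0:=2|\ell|^2-b^2,\qquad |F_2|\lap G|w|_1+\zeta.
\]

Fix $\sigma_0\in[1/\La,\la]$ and $\sigma=2^{12n}\sigma_0$ with $0\leq n\leq4N_0$. For $c\in\sigma_0\Z^2$ with $|c|\geq\la_3$, write $P_c:=P_{c,\sigma}$, $z_c:=P_cz$ and $\tilde z_c:=P_{c,2^{12}\sigma}z$. We claim that, for $1/\sigma_0\leq r\leq\La$,
\begin{equation}\label{eq:cap}
\big|(\partial_t+2c\cdot\nabla)A_r|z_c|^2\big|\lesssim\frac\sigma rA_r|\tilde z_c|^2+A_rg_c,\qquad \Big\|\sum_cg_c\Big\|\lap Z/\sigma,
\end{equation}
with $g_c$ independent of $r$. The lemma follows by summing over $n$ with weights $H^{-n/2}$. Indeed, for $n<4N_0$ the first terms on the right add up to $O(H^{1/2})\frac{\sigma_0}rA_r\rho_{c,\sigma_0}$. For $n=4N_0$ the weight is at most $\La^{-2}$, and we put that term in the defect.

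Since the potentials are real,
\[
(\partial_t+2c\cdot\nabla)|z_c|^2=-2\dv\im\big(\bar z_c(\nabla-ic)z_c\big)+2\im\bar z_c\big([P_c,V_0+V]z+P_cF_1+P_cF_2\big).
\]
After applying $A_r$, the divergence is $\lesssim\frac\sigma rA_r|\tilde z_c|^2$, by (A2). We turn to the other terms.

\emph{The terms $F_1$ and $F_2$.} Group the $c$ according to the nearest $a\in\la\Z^2$, and note that $P_c=P_cP_{a,C\la}$. In each group we apply \eqref{eq:source} with $\nu=1$. Since $|P_{a,C\la}z|\lap|w|_1$, the term $F_2$ contributes $\lap Z/\sigma$, by \eqref{eq:G}. For $F_1$, expand the three factors into $\la$-caps and use (A4), together with
\[
|P_{a,C\la}z|_{1/\sigma}\lap|P_{a,C\la}v|_{1/\sigma}+(A_{1/\sigma}|v|^4)^{1/2}.
\]
The first summand leads to Lemma \ref{lem:four}, in case (i) for $|h|^2m$ and in case (ii) for the other two terms. The second is controlled by the first term of \eqref{eq:X}, since $|F_1|\lap U|h_0|_1^2$.

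\emph{The potential $V_0$.} Here we may replace $z$ by $P_{>\la_3/4}z$, which is $\lap|w|_1$. Note that $|\nabla V_0|\lap G$. For $P_{\leq\sigma}V_0$, the difference in \eqref{eq:comm} is $\lap\sigma^{-1}\lb\sigma(x-y)\rb^4A_{1/\sigma}G(x)$. So the sum over $c$ is $\lap\sigma^{-1}(A_{1/\sigma}G)|w|_{1/\sigma}^2$. A dyadic piece $V_{0,\nu}$ at frequency $\nu>\sigma$ is $\lap\nu^{-1}A_{1/\nu}G$, and its term equals $2\im\bar z_cP_c(V_{0,\nu}z)$. To it we apply \eqref{eq:source}, with $F$ a multiple of $\nu^{-1}(A_{1/\nu}G)|w|_{1/\nu}$. In both cases \eqref{eq:G} gives the bound $Z/\sigma$.

\emph{The potential $V$.} Let $Q_{\mu,s}:=Q_{\mu,s}h_0+Q_{\mu,s}z$, so that $\mu^2s\|Q_{\mu,s}^2\|\lap Z$, and let $V_\mu:=L_\mu V$. By \eqref{eq:LQ} and (A1),
\begin{equation}\label{eq:Vmu}
|V_\mu(y)-V_\mu(x)|\lap\lb\sigma(x-y)\rb^4\cdot
\begin{cases}(\mu/\sigma)\,Q_{\mu,1/\mu}(x),&\mu\leq\sigma,\\ (\mu/\sigma)^2Q_{\mu,1/\sigma}(x),&\mu\geq\sigma.\end{cases}
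\end{equation}
By \eqref{eq:LQ} and \eqref{eq:comm}, the piece $L_0V$ contributes $\lap\sigma^{-1}\La^{-2}M_\la\leq Z/\sigma$.

Suppose that $\mu\geq1/r$, and expand both copies of $z$ into $\mu$-caps. Since $A_r$ removes all frequencies above $\mu$, only pairs $a\sim a'$ survive. By Lemma \ref{lem:Bessel} and \eqref{eq:Vmu},
\[
\sum_c\sum_{a\sim a'}|P_c\Pi_{a,\mu}z|\,\big|[P_c,V_\mu]\Pi_{a',\mu}z\big|\lap
\begin{cases}(\mu/\sigma)\,Q_{\mu,1/\mu}^2,&\mu\leq\sigma,\\ (\mu/\sigma)^2Q_{\mu,1/\sigma}^2,&\mu\geq\sigma.\end{cases}
\]
In both cases the norm is $\lap Z/\sigma$.

Suppose that $\mu<1/r$. Then $[P_c,V_\mu]z=[P_c,V_\mu]\tilde z_c$, and
\[
|z_c|\,\big|[P_c,V_\mu]z\big|\lesssim\Theta^C\frac\mu\sigma Q_{\mu,1/\mu}|\tilde z_c|_{1/\sigma}^2\leq\big(\mu\sigma+\Theta^{2C}\mu\sigma^{-3}Q_{\mu,1/\mu}^2\big)|\tilde z_c|_{1/\sigma}^2.
\]
Summed over $\mu<1/r$, the first summand gives the first term on the right of \eqref{eq:cap}. The second contributes $\lap Z/\sigma$, because $\sum_c|\tilde z_c|_{1/\sigma}^2\lap\sigma^2$.

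Finally, let $g_c$ be the sum of all the error terms above, including both alternatives for every $\mu$. It does not depend on $r$, and \eqref{eq:cap} follows.
\end{proof}

\subsection{Energy at low frequencies}

If $i\partial_ty+\Delta y=F(y)+\mathcal N$, where $F(y):=(|y|^2-b^2)y$, then direct computation gives
\begin{equation}\label{eq:energy}
\partial_te(y)=2\dv\im\big(\overline{(\Delta y-F(y))}\nabla y\big)+2\im(\nabla\bar y\cdot\nabla\mathcal N)+2\im\big(\overline{F(y)}\mathcal N\big).
\end{equation}

\begin{lemma}\label{lem:energy}
The function $\eta:=\sum_{n=0}^{4N_0}H^{-n/2}e(P_{\leq4^n\la_4}v)$ is a stream above scale $1/\la$, with velocity $0$, spread $\la_5$ and size $\lap\veps$.
\end{lemma}

\begin{proof}
Let $\nu:=4^n\la_4$, $y:=P_{\leq\nu}v$ and $\tilde y:=P_{\leq4\nu}v$. Since $|v-y|\lap|\nabla v|_1$, we have $\|e(y)\|_{\ul}\lap\veps$, and likewise for $\tilde y$. As after \eqref{eq:cap}, it suffices to show that
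\begin{equation}\label{eq:encap}
|\partial_tA_re(y)|\lesssim\frac\nu rA_r\big(e(y)+e(\tilde y)\big)+A_rg,\qquad \|g\|\lap\veps,
\end{equation}
for $1/\la\leq r\leq\La$. We use \eqref{eq:energy} with $\mathcal N=\mathcal N_0+P_{\leq\nu}f$, where $\mathcal N_0:=P_{\leq\nu}(|v|^2v)-|y|^2y$. By (A2) and $|y|\lesssim\la$, the divergence contributes $\lesssim\frac\nu rA_re(y)$. The terms with $f$ have norm $\lesssim\La^3\zeta\leq\veps$.

With $p:=\chi(\cdot/\nu)$, the trilinear expression $\mathcal N_0$ has symbol
\[
\mathfrak n:=p(\xi_1-\xi_2+\xi_3)-p(\xi_1)p(\xi_2)p(\xi_3).
\]
It vanishes unless some $|\xi_j|\geq\nu/3$. Since $A_r$ removes all frequencies above $\la$, every surviving source term has two factors of frequency $\gtrsim\nu$. Hence $\overline{F(y)}\mathcal N_0$ contributes $\lap(U^2+b^2)U^2|w|_1^2\lesssim G|w|_1^2$, which is acceptable by \eqref{eq:G}.

It remains to treat $\im(\nabla\bar y\cdot\nabla\mathcal N_0)$. Let $\mathfrak m_0:=p(\xi_4)\,\xi_4\cdot(\xi_1-\xi_2+\xi_3)\,\mathfrak n$. Up to a constant, this term is the quadrilinear expression in $(v,\bar v,v,\bar v)$ with symbol
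\[
\mathfrak m:=\mathfrak m_0(\xi_1,\xi_2,\xi_3,\xi_4)-\mathfrak m_0(\xi_2,\xi_1,\xi_4,\xi_3).
\]
Since $p$ is even and $p(0)=1$, $\mathfrak m$ vanishes when two of the $\xi_j$ are zero. It also vanishes when $\xi_1=\xi_2$ and $\xi_3=\xi_4$. Expand the four factors into $\la$-caps. Only centres with $|c_1-c_2+c_3-c_4|\leq5\la$ survive $A_r$. By (A4) and Lemma \ref{lem:four}, two cases remain.

\emph{Two centres $c_j,c_k$ have modulus less than $\la_2/2$.} The other two then have modulus $\gtrsim\nu$. By Taylor's formula, $\mathfrak m=\xi_j\cdot\mathfrak a+\xi_k\cdot\mathfrak a'$ with symbols as in (A4). So the term is $\lap U|\nabla\ell|_1|w|_1^2\leq G|w|_1^2$.

\emph{The set of centres has diameter less than $\la_1$.} By the support of $\mathfrak m$, all four caps then lie in $\nu/4\leq|\xi|\leq3\nu$. Write $\mathfrak m=(\xi_1-\xi_2)\cdot\mathfrak a+(\xi_3-\xi_4)\cdot\mathfrak a'$. Up to exchanging the two pairs, the term is a superposition of expressions $\nabla(f_1\bar f_2)f_3\bar f_4$, where $f_j$ is a translate of $\Pi_{c_j,\la}h_0$. By (A1), the translations cost polynomial factors, which the kernels of $\mathfrak a$ and $\mathfrak a'$ absorb.

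Let $Q_\mu:=Q_{\mu,1/\mu}h_0$, so that $\|\mu Q_\mu^2\|\leq\veps$. As in \eqref{eq:LQ}, one has $|\nabla L_0(f_1\bar f_2)|\lap\veps\La^{-3}$, which is acceptable, and $|\nabla L_\mu(f_1\bar f_2)|\lap\mu Q_\mu$. If $\mu\geq1/r$, then only the pairs $a\sim a'$ in $f_3\bar f_4$ survive $A_r$, and the contribution is $\lap\mu Q_\mu^2$. If $\mu<1/r$, then we use $|f_3f_4|\lap|\nabla\tilde y|_1^2\lesssim1$ to bound the contribution by a multiple of
\[
\Theta^C\mu Q_\mu|\nabla\tilde y|_1^2\lesssim\mu\la|\nabla\tilde y|_1^2+\Theta^{2C+1}\mu Q_\mu^2.
\]
After summing over $\mu<1/r$ and applying $A_r$, the first summand is $\lesssim\frac\la rA_re(\tilde y)$. This proves \eqref{eq:encap}.
\end{proof}

\subsection{Induction on frequency}

\begin{lemma}\label{lem:step}
Suppose that $X_\la(I)\leq\veps$, and let $t_0\in I$. Then
\[
X_{\la_7}(I)\lap\veps^{1/2}(M_\la(I)+Z),\qquad M_{\la_7}(I)\lap M_\la(\{t_0\})+Z.
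\]
\end{lemma}

\begin{proof}
Let $Y\lap M_\la+Z\lap\veps$ and $\eta$ be as in Lemmas \ref{lem:mass} and \ref{lem:energy}. At frequencies above $\la_4$ one has $v=z+\beta$. So Proposition \ref{prop:bilinear}, \eqref{eq:L5} and \eqref{eq:beta} give $\Q(P_{>\la_7}v)\lap Y^2+\veps Z$.

In the other two terms of $X_{\la_7}$, the first factor is $\lap\veps^{3/4}$. The second factor is $\lap|\beta|_{r'}^2+\sum_{c_*}|P_{c_*,\la}z|_{r'}^2$, where $c_*\in\la\Z^2$ ranges over the caps which meet its frequency support. By \eqref{eq:beta}, $\beta$ contributes $\lap\veps^{3/4}Z$. Now fix $c_*$, and note that $|c_*|\geq\la_7/2$.

For the first term we use $|v|^4\lesssim\eta+b^4+|P_{>\la_4}v|^4$. By Proposition \ref{prop:threequarters}, $\eta$ contributes $\lap\veps^{3/4}Y$. The constant contributes $\lap b^3\La M_\la\leq\veps M_\la$. By H\"older's inequality and \eqref{eq:L5}, the last summand contributes $\lap\||h_0|^5\|\lap\veps^{1/2}Z$.

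For the second term, with centres $c$ and $c'$, we use
\[
|\nabla P_{c,\la_7}v|_r^2\lap A_r\eta+A_r|v|^4+\sum_{c_0}A_r\rho_{c_0,\la},
\]
where $|c_0|\geq\la_3$ and $|c_0-c|\leq3\la_7$. The first two summands have just been treated. Since $|c_*-c'|\leq3\la_7$, one has $|c_*-c_0|\geq4\la_7$. Moreover, $\rho_{c_0,\la}$ is a stream of size $\lap\veps$. So Proposition \ref{prop:threequarters} again gives $\lap\veps^{3/4}Y$. This proves the first estimate.

Finally, \eqref{eq:transport} with $r=\La$ yields $\sup_t\|\rho_{c,\la}(t)\|_{\ul}\lesssim\|\rho_{c,\la}(t_0)\|_{\ul}+\|g_{c,\la}\|$. Summing over $c$ and using Lemma \ref{lem:mass} and $M(\beta)\lap\veps M_\la$ gives the second estimate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Set $\Theta:=\veps^{-2\gamma}$ and $H:=\veps^{-\gamma/(120N)}$. Since $\La\leq\veps^{-N/4}$, we can choose $N_0$ in terms of $N$ and $\gamma$. The powers of $\Theta$ lost above are absolute. So we can fix $\gamma$ such that, for small $\veps$, all the factors hidden in $\lap$ below are at most $\veps^{-1/8}$. For $0\leq j\leq17N$, let $X_j$ and $M_j$ be the quantities at level $\la=2\Theta^{-1}H^{7j}$. The last level is at most $\veps^\gamma/2$.

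On intervals of length at most one we have $X_0\lap\veps^{7/4}$, by the pointwise bounds, and hence $X_0\leq\veps$. If $X_j\leq\veps$ on an interval, then $X_{j+1}\leq\veps^{11/8}$ there, by Lemma \ref{lem:step}. Since $X_{j+1}$ is subadditive in the interval, it is at most $\veps$ on intervals which are longer by a factor $\veps^{-1/4}$. Therefore $X_j(I)\leq\veps$ for all $j\geq N$.

For $j\geq N$, let $Z_j:=X_j(I)+\veps^{1/4}M_j(I)\leq1$. Since $M_j(\{t_0\})\lesssim\La^2\zeta^2$, Lemma \ref{lem:step} gives
\[
Z_{j+1}\leq\veps^{1/8}Z_j+\veps^{-1/8}\La^5\zeta^2.
\]
Hence $M_{17N}(I)\leq\veps^{-1/4}(\veps^{2N}+2\veps^{-1/8}\La^5\zeta^2)\leq3\La^6\zeta^2$. Bernstein's inequality concludes the proof.
\end{proof}

\section{Well-posedness for non-decaying initial data}\label{sec:wp}

In this section we deduce Theorems \ref{thm:global} and \ref{thm:rate} from Proposition \ref{prop:main}, by a downward induction on the frequency.

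\subsection{Preliminaries}

The local theory in modulation spaces is standard; see \cite{BO}. For $s\in\N_0$, let $\|f\|_s:=\sum_{c\in\Z^2}\lb c\rb^s\|\Pi_{c,1}f\|_{L^\infty}$. The group $e^{it\Delta}$ is strongly continuous for this norm, and
\[
\|fg\|_s\lesssim\|f\|_s\|g\|_0+\|f\|_0\|g\|_s,\qquad \|f\|_{W^{s,\infty}}\lesssim\|f\|_s\lesssim\|f\|_{W^{s+3,\infty}}.
\]
By contraction and Gr\"onwall's inequality, \eqref{eq:NLS} has a unique maximal solution $u\in C([0,T^*),C_b^\infty(\R^2))$, which depends continuously on $u_0$ on compact subintervals. If $T^*<\infty$, then $\|u(t)\|_{W^{3,\infty}}$ is unbounded. By time reversal, it suffices to consider $t\geq0$.

Let $J=[t_0,t_1]\subseteq[0,T^*)$ and $K\geq1+b$, and suppose that $|u|\leq K$ and $|P_{>K/8}u|\leq\zeta$ on $J\times\R^2$. Then $u_K:=P_{\leq K}u$ solves \eqref{eq:NLS} up to the error
\begin{equation}\label{eq:trunc}
P_{\leq K}(|u|^2u)-|u_K|^2u_K=O(K^2\zeta).
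\end{equation}
Indeed, the left-hand side vanishes if $u$ is replaced by $P_{\leq K/8}u$. Thus
\begin{equation}\label{eq:rescale}
v(t,x):=K^{-1}u_K(t_0+K^{-2}t,K^{-1}x)
\end{equation}
solves the equation in \eqref{eq:v}, with $b/K$ in place of $b$ and $|f|\lesssim\zeta/K$. Let $R\geq\max(1,K|J|)$ and $\La:=KR$. By \eqref{eq:energy} and (A2), $|\partial_tA_\La e(v)|\lesssim\La^{-1}A_\La e(v)+\zeta$. Gr\"onwall's inequality then gives, for $t\in J$,
\begin{equation}\label{eq:localenergy}
E_R(u_K(t))\lesssim E_R(u_K(t_0))+K^5R^3\zeta.
\end{equation}

\begin{lemma}\label{lem:down}
Let $\delta\in(0,1/2]$ and $q\geq20$, and let $K$ be large in terms of $\delta$, $q$ and $b$. Suppose that $\max(1,K|J|)\leq R\leq K^2$, $b^3R\leq K^{2-\delta}$, $E_R(u_K(t_0))\leq K^{2-3\delta/2}$, and
\[
\|P_{>K/8}u\|_{L^\infty(J\times\R^2)}\leq K^{-q},\qquad \|P_{>K^{1/2}}u(t_0)\|_{L^\infty}\leq K^{-q}.
\]
Then $|u|\leq K$ and $|P_{>K^{1-\gamma\delta}}u|\leq K^{14-q}$ on $J\times\R^2$.
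\end{lemma}

\begin{proof}
Set $\veps:=K^{-\delta}$, $\zeta:=K^{-q}$ and $\La:=KR\leq K^3$, and let $v$ be as in \eqref{eq:rescale}. Then $\|e(v)\|_{\ul}=K^{-2}E_R(u_K)$, where $e(v)$ is formed with $b/K$. Whenever this is at most $\veps$, one has $|v|\lesssim\veps^{1/4}$ and hence $|u|\leq K/2$. As long as $|u|\leq K$, it is at most $\veps$, by \eqref{eq:localenergy}. By continuity, both bounds hold on all of $J$. Now apply Proposition \ref{prop:main} with $N:=\lceil q/\delta\rceil$, and undo the scaling.
\end{proof}

\subsection{Global well-posedness}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Fix $0<\delta<1-\kappa/2$ and an integer $q\geq50/(\gamma\delta)$. Let $T<T^*$, and set
\[
\tau(K):=\|P_{>K/8}u\|_{L^\infty([0,T]\times\R^2)},\qquad K_*:=K_0(1+T)^{\frac\kappa{2-\kappa-2\delta}},
\]
where $K_0$ is large in terms of $u_0$, $b$, $\kappa$, $\delta$ and $q$. We claim that, for $K\geq K_*$ and $K':=K^{1-\gamma\delta/2}$,
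\begin{equation}\label{eq:down}
\tau(K)\leq K^{-q}\quad\Longrightarrow\quad\tau(K')\leq(K')^{-q}\ \text{ and }\ \|u\|_{L^\infty([0,T]\times\R^2)}\leq K.
\end{equation}
Indeed, $R:=K(1+T)$ satisfies $R\leq R^\kappa\leq K^{2-2\delta}$. Since $u_0\in C_b^\infty(\R^2)$, its high-frequency tails decay faster than any power, and \eqref{eq:growth} gives $E_R(P_{\leq K}u_0)\lesssim K^{2-2\delta}$. So Lemma \ref{lem:down} applies on $[0,T]$ and yields $\tau(K')\lesssim K^{14-q}$. Since $(K')^{-q}\geq K^{25-q}$, this proves \eqref{eq:down}.

As $u\in C([0,T],C_b^\infty(\R^2))$, one has $\tau(K)\leq K^{-q}$ for all sufficiently large $K$. Every $K\geq K_*$ is reached from arbitrarily large frequencies by iterating $K\mapsto K'$. Hence $\tau(K)\leq K^{-q}$ for all $K\geq K_*$, and $|u|\leq K_*$. Bernstein's inequality gives $\|u(t)\|_{W^{k,\infty}}\lesssim K_*^{k+1}$ for $t\leq T$ and $k<q$. With $k=3$ this shows that $T^*=\infty$. Taking $\delta$ small and $q$ large gives \eqref{eq:poly}.
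\end{proof}

\subsection{Arbitrary bounded initial data}

For each frequency we split the time interval. On the first part the solution is assumed to be of moderate size. The second part is so short that little energy can gather.

\begin{proof}[Proof of Theorem \ref{thm:rate}]
After a change of phase and scaling, $b=0$ and $T^*=1$. Suppose that $\|u(t)\|_{W^{1,\infty}}\lesssim(1-t)^{-p}$. Set $\delta:=1/(40p)$, and let $q$ and $\tau$ be as above, for $T<1$. It suffices to prove \eqref{eq:down} for all $K\geq K_*$, with $K_*$ independent of $T$. The preceding argument then bounds $\|u(t)\|_{W^{3,\infty}}$ on $[0,1)$, which is a contradiction.

So assume that $\tau(K)\leq K^{-q}$, and let $t_K:=\min(T,1-K^{-\delta})$. On $[0,t_K]$ one has $\|u\|_{W^{1,\infty}}\lesssim K^{1/40}$, and \eqref{eq:trunc} holds with $\zeta=K^{-q}$. For $K^{1/3}\leq\nu\leq K^{1/2}$, set
\[
w:=P_{>\nu}u_K,\quad \ell:=P_{\leq\nu/100}u_K,\quad h:=u_K-\ell,\quad z:=w-\tfrac12\ell^2\Delta^{-1}\bar w.
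\]
Then $|h|\lesssim K^{1/40}\nu^{-1}$, and commuting $P_{>\nu}$ with $|\ell|^2$ or $\ell^2$ gains a factor $\nu^{-1}$. The normal form computation in the proof of Lemma \ref{lem:mass} therefore gives
\[
\big|(i\partial_t+\Delta-2|\ell|^2)z\big|_K\lesssim K^{1/10}\nu^{-1}|h|_K+K^{3-q},\qquad |z|_K\eqsim|w|_K.
\]
Since $z$ has frequencies $O(K)$, its mass flux contributes $O(A_K|z|^2)$ to $\partial_tA_K|z|^2$. Let $n(\nu)$ be the supremum of $|P_{>\nu}u_K|_K$ over $[0,t_K]\times\R^2$. By Gr\"onwall's inequality and the smoothness of $u_0$,
\[
n(\nu)\leq CK^{3-q}+K^{-1/5}n(\nu/100).
\]
Iterating $5q$ times gives $n(K^{1/2})\lesssim K^{3-q}$. Hence $|P_{>K^{1/2}}u|\lesssim K^{5-q}$ on $[0,t_K]\times\R^2$, by Bernstein's inequality. If $t_K=T$, then this proves \eqref{eq:down}.

Otherwise, let $R:=K^{1-\delta}$, and apply \eqref{eq:localenergy} on $[0,t_K]$ with $8K^{1/2}$ in place of $K$. Together with the last bound, this gives $E_R(u_K(t_K))\lesssim R^2=K^{2-2\delta}$. Since $K(T-t_K)\leq R$, Lemma \ref{lem:down} applies on $[t_K,T]$, with $q-6$ in place of $q$. We conclude that $|u|\leq K$ on $[0,T]\times\R^2$ and $\tau(K')\lesssim K^{20-q}$. This proves \eqref{eq:down}.
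\end{proof}

\end{document}
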